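# Strict convexity of limit shapes and quenched rate functions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the point-to-point free energy of a directed polymer in an i.i.d. environment is strictly concave in every dimension and at every positive temperature, provided the weights have all moments. Hence the quenched rate function is strictly convex, the quenched free energy is differentiable in the external field, and the walk obeys a law of large numbers in every disorder regime. At zero temperature, flat pieces occur only where the shape function equals the largest possible weight. For first-passage percolation on $\mathbb Z^d$ with nonatomic weights that have all moments, the limit shape is strictly convex for every $d\ge2$. The proof shows that a flat piece forces subpolynomial fluctuations, and then excludes such fluctuations.

## 1. Introduction

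### 1.1. The model

Let $d\ge2$. The directed model is specified by the following data.

(i) *The steps.* A finite set $\mathcal R$ generates $\mathbb Z^d$, and a linear form $t$, called the level, equals $1$ on $\mathcal R$. Examples are $\{e_1,\dots,e_d\}$ and, after a change of basis, the steps of space-time simple random walk. Let $\mathcal U$ be the convex hull of $\mathcal R$. Write $x\preceq y$ if a path with steps in $\mathcal R$ leads from $x$ to $y$.

(ii) *The environment.* The weights $(\omega_x)_{x\in\mathbb Z^d}$ are i.i.d. under $\mathbb P$, and $\mathbb E|\omega_0|^p<\infty$ for every $p$. A path $\gamma=(\gamma_0,\dots,\gamma_n)$ has weight $H(\gamma)=\sum_{j=1}^n\omega_{\gamma_j}$.

(iii) *The temperature.* For $0<\beta<\infty$ and $x\preceq y$, let
$$L(x,y)=\beta^{-1}\log\sum_{\gamma:x\to y}e^{\beta H(\gamma)},\qquad Q_{x,y}(\gamma)=e^{\beta H(\gamma)-\beta L(x,y)}.$$
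For $\beta=\infty$, let $L(x,y)=\max_\gamma H(\gamma)$, and let $Q_{x,y}$ be the point mass at the maximizer whose step sequence is lexicographically first. In both cases $L(x,z)\ge L(x,y)+L(y,z)$.

We also consider *first-passage percolation* (FPP). Here the nearest-neighbor edges of $\mathbb Z^d$ carry i.i.d. nonnegative weights $\tau_e$, and $T(x,y)$ is the least weight of an undirected path from $x$ to $y$. We assume that $\tau_e$ has no atoms and has all moments. The shape theorem [8, 15] gives a norm $\mu$ with $T(0,x)=\mu(x)+o(|x|)$ almost surely. Its unit ball is the limit shape.

### 1.2. Quenched free energy and large deviations

We recall some facts from [20]. For $\xi\in\mathcal U$, choose points $\hat x_n(\xi)\succeq0$ on level $n$, within bounded distance of $n\xi$, that are reached by steps from the smallest face of $\mathcal U$ containing $\xi$. The limit
$$g(\xi)=\lim_{n\to\infty}n^{-1}L(0,\hat x_n(\xi))$$
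exists almost surely. It is deterministic, concave and continuous on $\mathcal U$. The case $\beta=\infty$ follows by uniform approximation. We extend $g$ homogeneously, and superadditivity gives $\mathbb EL(0,u)\le g(u)$.

For $\beta<\infty$, this is the random walk in random potential of Rassoul-Agha, Seppäläinen and Yilmaz [21] with $V=\beta\omega_0$. With the external field $f_\lambda(\omega,z)=\lambda\cdot z$, its quenched free energy is
$$\Lambda_q(f_\lambda+V)=\max_{\xi\in\mathcal U}\{\lambda\cdot\xi+\beta g(\xi)\}-\log|\mathcal R|.\tag{1.1}$$
Under the corresponding quenched measure with free endpoint, $X_n/n$ satisfies a large deviation principle on $\mathcal U$ with rate function
$$I_q(\xi)=\Lambda_q(f_\lambda+V)+\log|\mathcal R|-\lambda\cdot\xi-\beta g(\xi).\tag{1.2}$$
The variational formulas of [21] characterize $\Lambda_q$. They do not decide whether $I_q$ is strictly convex, or even whether it has a unique zero.

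The annealing bound reads
$$g(\xi)\le g_a(\xi):=\beta^{-1}\big(\log\mathbb Ee^{\beta\omega_0}+\operatorname{Ent}(\xi)\big)\in(-\infty,\infty],$$
where $\operatorname{Ent}(\xi)$ is the largest entropy of a law on $\mathcal R$ with mean $\xi$.

### 1.3. Flat pieces: Earlier work

Strict convexity of the limit shape for nonatomic weights is one of the basic conjectures of FPP; see [3]. Both independence and some condition on atoms are needed. Stationary weights can produce any symmetric convex body [12], and a large atom at the optimal weight produces a flat piece [11]. Lalley [16] gave a conditional criterion.

In 2026, a manuscript by OpenAI [19] gave a proof of strict convexity for planar FPP with exponential weights, and of differentiability for planar Gamma weights. Janjigian, Rassoul-Agha and Seppäläinen [13] proved differentiability for the planar corner growth model with general weights. In [14] they report later improvements of [19] and announce an adaptation of its strict convexity argument to that planar model. We know of no earlier proof of strict convexity for any weight law in FPP with $d\ge3$, nor of its analog for lattice polymers with $d\ge3$ throughout strong disorder.

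### 1.4. Organization of the article

Section 2 states the results, and Section 3 collects preliminary estimates. Section 4 proves an upper bound on fluctuations, and Sections 5 and 6 prove a lower bound. Section 7 combines the two. Section 8 treats FPP.

## 2. Results

### 2.1. The directed i.i.d. case

**Theorem 2.1.** *For every $d\ge2$ and $0<\beta<\infty$, the function $g$ is strictly concave on $\mathcal U$.*

**Corollary 2.2.** *Let $0<\beta<\infty$. Then $\lambda\mapsto\Lambda_q(f_\lambda+V)$ is continuously differentiable on $\mathbb R^d$, and $I_q$ is strictly convex on $\mathcal U$. For every $\lambda$, every $\varepsilon>0$ and almost every $\omega$, the quenched probability that $|X_n/n-\nabla_\lambda\Lambda_q(f_\lambda+V)|>\varepsilon$ decays exponentially in $n$.*

**Theorem 2.3.** *Let $d\ge2$ and $\beta=\infty$. If $g$ is affine on a nondegenerate segment of $\mathcal U$, then $g=\operatorname{ess\,sup}\omega_0$ on that segment. In particular, $g$ is strictly concave unless $\omega_0$ has an atom at its essential supremum.*

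### 2.2. First-passage percolation

**Theorem 2.4.** *For every $d\ge2$, the limit shape of FPP with nonatomic weights that have all moments is strictly convex.*

### 2.3. Two bounds on fluctuations

In the directed model, fix $\xi$ in the relative interior $\operatorname{ri}\mathcal U$ and a linear form $h\ge g$ with $h(\xi)=g(\xi)$. Write $\hat x_n=\hat x_n(\xi)$ and
$$\mathcal F=\{\rho\in\mathcal U:g(\rho)=h(\rho)\}.$$

**Proposition 2.5.** *If $\xi$ is not an extreme point of $\mathcal F$, then for all $c>0$ and $p<\infty$,*
$$\big\|\big(L(0,\hat x_n)-h(\hat x_n)\big)^-\big\|_p=O(n^c).$$

**Proposition 2.6.** *Assume one of the following:*

*(a) $\beta=\infty$ and $g(\xi)<\operatorname{ess\,sup}\omega_0$;*

*(b) $\beta<\infty$, $\mathcal F\subset\operatorname{ri}\mathcal U$, and $g<g_a$ on $\mathcal F$.*

*Then there are $\chi,\delta>0$ such that, for all large $N=2^n$ and all $w\in\mathbb R$,*
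$$\mathbb P\big(|L(0,\hat x_N)-w|>N^\chi\big)\ge\delta^2.$$

### 2.4. Additional remarks and open problems

The idea behind Proposition 2.5 is as follows. Long paths toward extreme points of $\mathcal F$ are made of nearly costless pieces that lie in thin tubes. A traveler in direction $\xi$ crosses many independent copies of these tubes, and so finds such pieces with high probability. The only remaining cost is that of joining the pieces, and it is paid at a much smaller scale.

This outline parallels the planar argument of [19]. There, crossings extracted from geodesics toward the ends of a face contract an excess cost from one scale to the next. Independent parallel trials and the counting of disjoint crossings also appear in [19], and the counting goes back to Kesten [15]. Approximation by convex combinations of good increments is due to Alexander [1]. The extra difficulty for $d\ge3$ is that $\mathcal F$ may be lower-dimensional, while nothing is known about the transverse scales. We therefore build the scaling norms from the paths themselves.

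The known lower bounds on fluctuations in [4, 9, 18] are planar, and they are logarithmic unless curvature is assumed. So we must prove Proposition 2.6. Its proof uses antichains, as does [9], and a comparison of nested maxima in the manner of Dekking and Host [10].

Our results give no modulus of convexity, and uniform curvature remains open. We do not treat general step-dependent potentials, which would cover random walk in random environment.

## 3. Preliminaries

By rescaling the weights we take $\beta\in\{1,\infty\}$. **From now on, $h(y-x)$ is subtracted from $L(x,y)$, and $h$ is subtracted from $g$ and $g_a$.** Thus $g\le0$ and $\mathcal F=\{\rho\in\mathcal U:g(\rho)=0\}$. The abbreviation w.h.p. means with probability tending to one as $n\to\infty$.

We use the following bound on greedy lattice animals [17]. If $Y_x\ge0$ are i.i.d. and belong to $L^{d+1}$, then, almost surely and in $L^1$,
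$$\lim_{n\to\infty}\frac1n\max_{A}\sum_{x\in A}Y_x\le C\|Y_0\|_{d+1},\tag{3.1}$$
where $A$ ranges over connected sets of $n$ sites containing $0$. Splitting into residue classes extends the upper bound to stationary fields with a bounded range of dependence.

Reveal the weights level by level. If $t(u)=n$, each martingale increment of $L(0,u)$ has $L^p$ norm at most twice that of the largest of $O(n^d)$ variables $|\omega_x|$. This is at most $C_pn^{1/6}$, so Burkholder's inequality gives
$$\|L(0,u)-\mathbb EL(0,u)\|_p\le C_pn^{2/3}.\tag{3.2}$$
Taking $p$ large, we get
$$\mathbb E\max_{|x|\le n}L(0,x)^+=o(n).\tag{3.3}$$

For $B\subset\mathbb R^d$, define $L^B(a,b)$ using only paths that stay in $a+B$. Fix $B$, $M$ and $l\ge2$, and sample $\gamma$ from $Q_{0,v}$ with $t(v)=n$. W.h.p., every partition of $\gamma$ into at most $Mn/l$ subpaths $a_k\to b_k$, each having at most $l$ steps and staying in $a_k+B$, satisfies
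$$\sum_kL^B(a_k,b_k)\ge L(0,v)-CM(n/l)\log l.\tag{3.4}$$
For $\beta=\infty$ the sum equals $L(0,v)$. For $\beta=1$ there are at most $(Cl)^{dMn/l}$ sequences of endpoints, and the paths compatible with one sequence have total probability $\exp\{\sum L^B-L(0,v)\}$. A union bound proves (3.4).

**Lemma 3.1.** *Let $\rho\in\mathcal F$, and cut a sample from $Q_{0,\hat x_n(\rho)}$ into blocks of $l$ steps, the last possibly shorter. Let $u_k$ be their increments and $L_k$ the values of $L$ between their endpoints. There are $\varepsilon(l)\to0$ such that the following hold w.h.p.*

*(a) $\sum_k(|g(u_k)|+L_k^+)\le\varepsilon(l)n$.*

*(b) If $\rho$ is extreme in $\mathcal F$, then $\sum_k|u_k-t(u_k)\rho|\le\varepsilon(l)n$.*

*Proof.* Tile $\mathbb Z^d$ by cubes of side $l$. To each cube attach the maximum of $(L(x,x+u)-g(u))^+$ over $x$ in the cube and $t(u)\le l$. By (3.2), this variable has $L^{d+1}$ norm $o(l)$. The field has a bounded range of dependence, and boundedly many blocks start in each cube. So (3.1) gives $\sum(L_k-g(u_k))^+\le o_l(1)n$. By (3.4), $\sum L_k\ge-o_l(1)n$. Since $g\le0$, part (a) follows.

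The measures $(l/n)\sum_k\delta_{u_k/l}$ have bounded mass and support. Take any weak limit along paths satisfying (a), with $l\to\infty$ and $n/l\to\infty$. It is carried by $\mathbb R_+\mathcal F$ and has first moment $\rho$. If $\rho$ is extreme, it is carried by $\mathbb R_+\rho$. This proves (b). ∎

## 4. Fluctuations inside a flat piece

Assume that $\xi$ is not extreme in $\mathcal F$. Write $\xi=\sum_{\rho\in\mathcal E}\alpha_\rho\rho$, where $\mathcal E$ is a finite set of extreme points and all $\alpha_\rho>0$. Note that $\xi\notin\mathcal E$. Let $\gamma^\rho$ be a sample from $Q_{0,\hat x_n(\rho)}$. In this section $m$ and $1/\varepsilon$ are powers of two, and $n\to\infty$ always precedes $m\to\infty$.

### 4.1. Norms adapted to the paths

Put $y(u)=u-t(u)\xi\in\ker t$. For a real function $f$ along a path, let
$$K_m(f)=\inf_\phi\Big\{\max_j|f_j-\phi_j|+\frac mn\sum_j|\phi_j-\phi_{j-1}|\Big\}.$$
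This is the $K$-functional of interpolation theory. It is a seminorm, $K_m$ increases with $m$, and $K_m/m$ decreases. With $\lambda_m=1+\log m$, define random norms on $\ker t$ by
$$N_{m,n}(\theta)=\lambda_m|\theta|+\sum_{\rho\in\mathcal E}K_m\big(\theta\cdot y(\gamma^\rho)\big)\le Cm|\theta|.$$
Restrict $n$ to a subsequence along which $(N_{m,n})_m$ converges in law. Fix a point $(N_m)_m$ in the support of the limit. Let $B_m$ be the unit ball of the deterministic norm
$$\|u\|_m=\max\Big\{\frac{|t(u)|}m,\ \sup_{\theta\ne0}\frac{\theta\cdot y(u)}{N_m(\theta)}\Big\}.$$
The properties above give
$$\varepsilon B_m\subset B_{\varepsilon m}\subset B_m,\qquad \frac{|u|}{Cm}\le\|u\|_m\le\frac{C|u|}{\lambda_m}.\tag{4.1}$$

Choose an Auerbach basis $\theta_1,\dots,\theta_{d-1}$ for $N_m$, that is, a basis of unit vectors whose dual basis also consists of unit vectors. Set
$$A_mu=\big(t(u)/m,\ \theta_1\cdot y(u),\dots,\theta_{d-1}\cdot y(u)\big).$$
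We write rescaled points as $z=(z_0,\dots,z_{d-1})$ and measure them in the maximum norm. Then $|A_mu|\le\|u\|_m\le d|A_mu|$. By (4.1), lattice steps have rescaled size $o(1)$.

Apply Lemma 3.1(b) with $l=\lfloor\sqrt m\rfloor$, and take $\phi$ constant on blocks. This gives $\sigma_m\to\infty$ with $\sigma_m=o(m)$ such that, w.h.p., each coordinate of each $\gamma^\rho-t(\gamma^\rho)\rho$ has $K_m\le\sigma_m$. Let $\Omega_{m,n}$ be the event that this holds and that $\frac12N_m\le N_{m,n}\le2N_m$. Then
$$\liminf_{n}\mathbb P(\Omega_{m,n})>0\quad\text{for each large }m.\tag{4.2}$$

Define the thin tubes
$$B_m^\rho=\{u\in B_m:|u-t(u)\rho|\le\sigma_m\}.$$
On $\Omega_{m,n}$, the functions $\theta_i\cdot y(\gamma^\rho)$ and the coordinates of $(\gamma^\rho-t(\gamma^\rho)\rho)/\sigma_m$ all have $K_m\le2$. Take a minimizing $\phi$ for each. Cut the path every $m$ steps, and whenever one of these $\phi$ has accumulated variation $1$ since the last cut. This splits $\gamma^\rho$ into at most $C_1n/m$ *pieces*, and any two vertices of a piece differ by an element of $C_1B_m^\rho$.

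A *segment* is a subpath of a piece with at least one step. Segments are *disjoint* if they share no step. When $\rho$ is understood, $L^\circ$ denotes $L^B$ with $B=C_1B_m^\rho$.

### 4.2. Attainable displacements

Let $C_0$ be a bound on $K_m(t(\gamma^\rho)/m)$. In the directed model $C_0=1$. Put $C_2=2\sum_\rho(\alpha_\rho^{-1}+C_0)$ and fix a large $\Theta\ge8dC_2$. A pair $(a,b)$ is *$m$-straight* if
$$a=\lfloor x\rfloor,\qquad b=\lfloor x+s(\xi+y)\rfloor$$
for some $x\in\mathbb R^d$, some length $s\in[s_0,2\Theta m]$, and some $y\in\ker t$ with $\|\Theta my\|_m\le4$. Since $\xi\in\operatorname{ri}\mathcal U$, we can take $\Theta$ and $s_0$ so large that this implies $a\preceq b$.

By (4.1), a slope $y$ allowed at scale $m$ is allowed at smaller scales. Hence, for large $m$, an $m$-straight pair can be subdivided into $\varepsilon m$-straight pairs. Let
$$R_m=\max\{L(a,b)^-:(a,b)\text{ is $m$-straight},\ a\in B_m\},\qquad r(m)=\|R_m\|_p.$$

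For large $n$, the pair $(0,\hat x_n)$ is $m$-straight when $n\le m<2n$. So it suffices to prove $r(m)=O(m^c)$ when $p\ge2$ and $cp\ge4d$.

Suppose that this fails. Restrict $m$ to the infinite sequence of scales at which $r(m)/m^c$ sets a record, and write $r=r(m)$. Along this sequence, eventually,
$$r\ge m^c,\qquad r(\varepsilon m)\le\varepsilon^cr.\tag{4.3}$$
All limits in $m$ are now taken along a fixed nonprincipal ultrafilter on this sequence. The phrase "for large $m$" refers to this ultrafilter.

Let $\hat R_\varepsilon$ be the largest $L(a,b)^-$ over $\varepsilon m$-straight pairs with $a\in CB_m$, where $C$ is fixed and as large as needed. The lattice points of $CB_m$ are covered by $O(\varepsilon^{-d})$ lattice translates of $\varepsilon B_m$. Thus
$$\mathbb E\hat R_\varepsilon^p\le C\varepsilon^{cp-d}r^p\le C\varepsilon^6r^p.\tag{4.4}$$
In particular, $L(a,b)\ge-\hat R_\varepsilon$ for all $a\in CB_m$ and all $b$ with $b-a\in\varepsilon(\Theta m\xi+2B_m)$. We call such a pair a *connection*.

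Let $\mathcal A$ be the set of $(z,w)\in\mathbb R^d\times\mathbb R$ such that, for every $\eta>0$,
$$\lim_m\mathbb P\big(\exists\,a\preceq b:\ |A_ma|\le\eta,\ |A_mb-z|\le\eta,\ L(a,b)\ge(w-\eta)r\big)=1.\tag{4.5}$$
Put $\mathcal A_0=\{z:(z,0)\in\mathcal A\}$.

**Lemma 4.1.** *The set $\mathcal A$ is closed, contains $0$, is closed under addition, and has no point with $w>0$.*

*Proof.* The first two claims are immediate. Given $(z,w),(z',w')\in\mathcal A$, translate the event for the second point by a lattice vector whose image tends to $z+(\Theta\varepsilon,0)$. For $\eta\le\varepsilon/2d$, a connection joins the two passages. Use (4.4) and let $\varepsilon\to0$.

Suppose that $(z,w)\in\mathcal A$ with $w>0$. Adding connections at both ends gives a deterministic lattice vector $u$ with
$$t(u)\ge\varepsilon m,\qquad|u|\le Cm,\qquad\mathbb P\big(L(0,u)<wr/2\big)\le C\varepsilon^6$$
for large $m$. Start at $x_0=0$. Put $x_{j+1}=x_j+u$ if $L(x_j,x_j+u)\ge wr/2$, and $x_{j+1}=x_j+\hat x_m$ otherwise.

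Each passage depends only on weights within distance $Cm$ of its start. Take $k=\lceil C'/\varepsilon\rceil$ with $C'$ large. Given $x_{j-k}$, there are at most $k+1$ candidates for $x_j$, and the weights near them are still i.i.d. Hence step $j$ is of the second kind with probability at most $Ck\varepsilon^6$. By Cauchy–Schwarz, the expected loss on that event is at most $Ck\varepsilon^3r$.

For small $\varepsilon$ we obtain $\mathbb EL(x_j,x_{j+1})\ge wr/4$ for all $j\ge k$. With $m$ fixed and $j\to\infty$, superadditivity contradicts (3.3). ∎

A segment from $a$ to $b$ has *displacement* $A_m(b-a)$ and *value* $L^\circ(a,b)/r$. Call a class of segments *rare* if, for every $\delta\in(0,1)$ and large $m$,
$$\lim_n\mathbb P\big(\Omega_{m,n}\text{ occurs, and some }\gamma^\rho\text{ has at least }\delta n/m\text{ disjoint segments in the class}\big)=0.$$

**Lemma 4.2.** *The following classes are rare:*

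*(a) segments with displacement in $\mathcal K$ and value at least $w$, where $\mathcal K$ is compact and $\mathcal K\times\{w\}$ is disjoint from $\mathcal A$;*

*(b) segments with value at most $-\eta$, where $\eta>0$;*

*(c) segments whose displacement is at distance at least $\eta>0$ from $\mathcal A_0$.*

*Proof.* (a) Fix $\rho$ and $z\in\mathcal K$, and choose $\eta$ for which (4.5) fails. Let $E$ be the event that there are $a\in\frac\eta4B_m^\rho$ and $b$ with $|A_m(b-a)-z|\le\eta/4$ and $L^\circ(a,b)\ge wr$.

This event depends only on weights within $C\sigma_m$ of the line $\mathbb R\rho$. Because $\xi\ne\rho$, its translates by $\hat x_j$ are independent when $j$ runs through the multiples of $\lceil C'\sigma_m\rceil$. The number of such $j\le\eta m/8$ tends to infinity, and each of these translates implies the event in (4.5). Therefore $\mathbb P(E)\to0$.

Say that a lattice point $x$ has a *crossing* if there are $a\in x+(C_1+1)B_m^\rho$ and $b$ with $A_m(b-a)\in\mathcal K$ and $L^\circ(a,b)\ge wr$. Cover $\mathcal K$ by finitely many of the neighborhoods just used, and cover the tube by boundedly many smaller tubes. This shows that the probability $q_m$ of a crossing tends to zero.

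Take a maximal $1$-separated subset of $\mathbb Z^d$ for the norm with unit ball $B_m^\rho$. Assign to each piece a point of this set within distance $1$ of its start. Consecutive points are within distance $C_1+2$, so there are at most $C^{n/m}$ possible sequences. There are at most $2^{M+C_1n/m}$ ways to distribute $M=\lceil\delta n/m\rceil$ ordered segments among the pieces.

For prescribed points, crossings occur in $M$ successive nonoverlapping intervals of levels with probability at most $q_m^M$. To see this, stop at the first level by which the next crossing is completed, and use the independence of the higher levels. The total probability is thus at most $C^{n/m}(2q_m)^M$. For large $m$ this tends to zero as $n\to\infty$.

(b) Suppose there are $\lceil\delta n/m\rceil$ disjoint segments of value at most $-\eta$. Scan each of the remaining parts of the pieces from the left. When the scanned segment first has value at least $\eta'>0$, split off its last step and start again. By (a) and Lemma 4.1, we may assume that this happens fewer than $n/m$ times.

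We obtain a partition into at most $C'n/m$ segments, with $C'$ independent of $\eta'$. Each has value less than $\eta'$ or is a single step. By (3.1) and (4.3), the single steps of value at least $\eta'$ contribute w.h.p. at most
$$Cn\big\||\omega_0|\mathbf 1\{|\omega_0|>\eta'r/2\}\big\|_{d+1}\le n/m$$
to $\sum L^\circ$. With $\eta'=\eta\delta/2C'$ we get $\sum L^\circ\le(1-\eta\delta r/2)n/m$. This contradicts (3.4) w.h.p., since $L(0,\hat x_n(\rho))=o(n)$ and $\log m=o(r)$.

(c) Let $\mathcal K=\{z:|z|\le C_1,\ \operatorname{dist}(z,\mathcal A_0)\ge\eta\}$. Since $\mathcal A$ is closed, it misses $\mathcal K\times\{-\eta'\}$ for some $\eta'>0$. Apply (a) and (b). ∎

**Lemma 4.3.** *The set $\mathcal A_0$ contains the cone $\Gamma=\{z:z_0\ge C_2\sum_{i\ge1}|z_i|\}$.*

*Proof.* Let $\mathcal C_\kappa$ be the closed convex cone generated by $\mathcal A_0\cap\{|z|\le\kappa\}$, and let $\mathcal C=\bigcap_{\kappa>0}\mathcal C_\kappa$. By Carathéodory's theorem and rounding of the coefficients, every point of $\mathcal C_\kappa$ is within $d\kappa$ of the semigroup $\mathcal A_0$. Hence $\mathcal C\subset\mathcal A_0$.

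We first show that segments whose displacement is at distance at least $\eta$ from $\mathcal C$ are rare. By compactness, such a displacement is at distance at least $\eta/2$ from $\mathcal C_\kappa$, for a fixed small $\kappa$. Tile rescaled space by cubes of side $\kappa/4$. From the start of the segment, go to its last visit to the current cube, take one more step, and repeat. This splits the segment into at most $C\kappa^{-d}$ parts with displacements of size at most $\kappa/2$. One of them must be at a distance from $\mathcal A_0$ that is bounded below in terms of $\eta$ and $\kappa$. Lemma 4.2(c) applies.

Now let $\psi(z)=\sum_{i\ge1}\psi_iz_i-\psi_0z_0$ be nonpositive on $\mathcal C$. By duality, it suffices to prove
$$\max_{i\ge1}|\psi_i|\le C_2\psi_0.\tag{4.6}$$

Fix $\eta>0$ and a large $m$. By (4.2) and the preceding argument, for large $n$ there is a realization in $\Omega_{m,n}$ in which each path has fewer than $n/m$ disjoint segments with $\psi(\text{displacement})\ge\eta$.

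Put $f=\psi(A_m\gamma^\rho)$. Cut at the ends of the pieces, and whenever $f$ rises by $\eta$ above its minimum since the last cut. There are $O(n/m)$ cuts. Let $\phi$ be this running minimum. Then $|f-\phi|\le2\eta$, and $\phi$ increases only at cuts, by at most $2\eta$ each time. The final value of $f$ is $(n/m)(s_\rho+o(1))$, where $s_\rho=\psi(A_m(m\rho))$. Consequently
$$s_\rho\le C\eta,\qquad K_m(f)\le|s_\rho|+C\eta.$$
Since $\sum\alpha_\rho s_\rho=-\psi_0$ and $\eta$ is arbitrary, we get $\psi_0\ge0$ and $|s_\rho|\le\psi_0/\alpha_\rho+C\eta$.

Let $\theta=\sum_{i\ge1}\psi_i\theta_i$, which we may assume is nonzero. Then $\theta\cdot y(\gamma^\rho)=f+\psi_0t(\gamma^\rho)/m$, and so
$$\max_{i\ge1}|\psi_i|\le N_m(\theta)\le2N_{m,n}(\theta)\le2\lambda_m|\theta|+C_2\psi_0+C\eta.$$

It remains to show that $\lambda_m|\theta|\to0$. The vector $y_m=\lambda_m\theta/|\theta|$ lies in $B_m$. Let $z^*=\lim A_my_m$. For fixed $s\ge0$, the point $\lfloor C(1+s)\lambda_m\xi+sy_m\rfloor$ is reached in $O(\log m)=o(r)$ steps, and its image tends to $sz^*$. Thus the ray through $z^*$ lies in $\mathcal A_0$, and hence in $\mathcal C$. Therefore $\lim\lambda_m|\theta|=\psi(z^*)\le0$. This proves (4.6). ∎

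### 4.3. The upper bound

*Proof of Proposition 2.5.* We first show that $R_m/r\to0$ in probability. Let $(a,b)$ be $m$-straight with $a\in B_m$. If its length is at most $4\Theta\varepsilon m$, then $L(a,b)\ge-2\hat R_\varepsilon$. Otherwise, by the choice of $\Theta$, the point $A_m(b-a)-(2\Theta\varepsilon,0)$ is within $o(1)$ of $\Gamma$.

Take a finite $\varepsilon/4d$-net of the pairs $(z,z')$ in a large ball that satisfy $z'-z\in\Gamma$. By Lemma 4.3, with probability tending to one, each pair in the net is approximated within $\varepsilon/4d$ by the images of points $a',b'$ with $L(a',b')\ge-\varepsilon r$. For a suitable pair, $(a,a')$ and $(b',b)$ are connections. Hence
$$\mathbb P(R_m\le2\hat R_\varepsilon+\varepsilon r)\to1,$$
and (4.4) gives the claim.

Next we control large values of $R_m$. Define $Y_j$ like $\hat R_\varepsilon$, using only pairs that start in the slab $\{j\varepsilon m\le t<(j+1)\varepsilon m\}$. There are $O(1/\varepsilon)$ relevant slabs, and the range of dependence of $(Y_j)$ is bounded uniformly in $\varepsilon$. Subdividing straight pairs gives
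$$R_m\le\sum_jY_j\le Cr/\varepsilon+\sum_jY_j\mathbf 1\{Y_j>r\}.$$
Split the indices into residue classes and apply Rosenthal's inequality for nonnegative independent variables. By (4.4), the last sum has $p$th moment at most $C\varepsilon^5r^p$.

For a fixed small $\varepsilon$ we conclude that
$$r=\|R_m\|_p\le\|R_m\wedge(Cr/\varepsilon)\|_p+r/2=o(r)+r/2.$$
This contradiction proves that $r(m)=O(m^c)$. ∎

## 5. Localization at positive temperature

In this section and the next, $N=2^n$, $v=\hat x_N$ and $Q=Q_{0,v}$. We write $X$ for the canonical path under $Q$ and $\gamma$ for a sample, and we set
$$q_j=Q(X_j=\gamma_j).$$
Let $s$ be uniform on $\{1,\dots,N\}$ and $k$ uniform on $\{0,\dots,n-1\}$, independently of everything else. Put $m=2^k$. The probability $\mathbf P$ includes these choices.

Shifting $k$ by a constant, or $s$ by a bounded multiple of $m$, changes the law of $(k,s)$ by $O(1/n)$ in total variation. A window of length $O(m)$ around $s$ leaves $[0,N]$ with probability $O(1/n)$. We discard this event without further comment.

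For the rest of this section assume condition (b) of Proposition 2.6. See [5] for related localization results with Gaussian weights.

**Lemma 5.1.** $\displaystyle\lim_{c\downarrow0}\limsup_{n}\mathbf P(q_s<c)=0$.

*Proof.* Choose $\varepsilon>0$ such that $\{\rho\in\mathcal U:g(\rho)\ge-\varepsilon\}$ lies in $\operatorname{ri}\mathcal U$ and $g_a\ge4\varepsilon$ on it. Fix $\delta>0$ and a large $l$. Let $x,y$ be the endpoints of the block of $l$ steps that contains step $s$. Let $D$ be the set of sites other than $x$ on paths from $x$ to $y$.

By Lemma 3.1(a) and (3.1), for large $M$ and $n$ the following hold with probability at least $1-\delta$:
$$g(y-x)\ge-\varepsilon l,\qquad L(x,y)\le\varepsilon l,\qquad\max_D|\omega|\le M.\tag{5.1}$$
By Stirling's formula and monotone convergence, we can also arrange that
$$\mathbb E\big[e^{L(x,y)};\ \max_D|\omega|\le M\big]\ge e^{2\varepsilon l}$$
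for all deterministic $x,y$ that are $l$ levels apart and satisfy the first condition.

For such $x,y$, let $E$ be the event that (5.1) holds and $Q(X\text{ meets }D)\le e^{-2Ml}$. On $E$, replacing the weights in $D$ by any values in $[-M,M]$ multiplies $e^{L(0,v)}$ by at most two. It leaves $L(0,x)$ and $L(y,v)$ unchanged. Averaging over the new weights gives
$$\mathbb E\,Q(X\text{ visits }x,y)\ge\tfrac12e^{\varepsilon l}\,\mathbb E\big[Q(X\text{ visits }x,y);E\big].$$
Summing over $x,y$, we see that $E$ occurs for the sampled block with probability at most $2e^{-\varepsilon l}\le\delta$.

So $Q(|X_s-\gamma_s|\le Cl)>e^{-2Ml}$ with probability at least $1-2\delta$. At most $Cl^de^{2Ml}$ sites on level $s$ have a neighborhood of this mass. Hence $\mathbf P(q_s<c)\le2\delta+Cl^de^{2Ml}c$. ∎

**Lemma 5.2.** *Fix $K\ge3$ and $\eta>0$. Let $W_-=[s-Km,s-m]$ and $W_+=[s+m,s+Km]$. With $\mathbf P$-probability tending to one,*
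$$Q(X_i=\gamma_i\mid X_j=\gamma_j)\ge(1-\eta)q_i\quad\text{for all }i\in W_-,\ j\in W_+.$$

*Proof.* Let $p_i=Q(X_s\in\cdot\mid X_i=\gamma_i)$. Given $\omega$ and $s$, this is a martingale for $i\le s$ and a reverse martingale for $i\ge s$. It is bounded by one in $\ell^2$. Each time belongs to $W_\pm$ for boundedly many $k$. By orthogonality and Doob's inequality, the $\ell^2$ oscillation of $p_i$ on each window tends to zero in probability.

The same is true in $\ell^1$. Indeed, at most $1/c$ sites on level $s$ have $Q$-mass at least $c$. By Lemma 5.1 and Doob's inequality, the remaining sites have small mass under all $p_i$ simultaneously, with high probability when $c$ is small.

Let $\mathcal C_\pm$ be the set of paths that meet $\gamma$ at a time in $W_\pm$. If the set of meeting times intersects $W_-$ but not $W_+$, its distance from $s+2m$ lies between $m$ and $(K+2)m$. For a given point and a given set, this is possible for boundedly many $k$. The opposite case is symmetric. Thus $\mathbf EQ(\mathcal C_-\triangle\mathcal C_+)=O(1/n)$.

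Also $Q(\mathcal C_-)\ge q_{s-m}$, which is bounded below in probability. So the two laws $Q(X_s\in\cdot\mid\mathcal C_\pm)$ are asymptotically equal. By the Markov property at the first meeting in $W_-$, or at the last meeting in $W_+$, they are convex combinations of the $p_i$ in the respective windows. Therefore
$$\max_{i\in W_-,\,j\in W_+}\|p_i-p_j\|_1\to0$$
in probability. Finally, the Markov property and Cauchy–Schwarz give
$$\frac{Q(X_i=\gamma_i\mid X_j=\gamma_j)}{q_i}=\sum_x\frac{p_i(x)p_j(x)}{Q(X_s=x)}\ge\Big(\sum_x\sqrt{p_i(x)p_j(x)}\Big)^2.\qquad∎$$

## 6. A lower bound on fluctuations

Assume either condition of Proposition 2.6. Let $I_k$ be the dyadic interval of length $2^k$ that contains $s$, and write $J=I_k=(a,b]$.

### 6.1. Raising weights along the path

Let $\tilde\omega$ be an independent copy of $\omega$, and let $\nu$ be the law of the configuration $\zeta=(\omega,\tilde\omega,\gamma)$. A *raise at time $j$* exchanges $\omega_{\gamma_j}$ and $\tilde\omega_{\gamma_j}$. It is allowed when the latter is larger. A raise never decreases $Q(\gamma)$.

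Write $\zeta\le_I\zeta'$ if $\zeta'$ is obtained from $\zeta$ by raises at times in $I$. For such a pair, let $\Delta$ and $\Delta_j$ be the increases of $L(0,v)$ and $L(0,\gamma_j)$. If $I\subset(0,j]$, then
$$\Delta\ge q_j(\zeta)\Delta_j.\tag{6.1}$$
For $\beta=1$ this follows from $e^\Delta\ge1-q_j+q_je^{\Delta_j}$. For $\beta=\infty$ it is immediate.

**Lemma 6.1.** *(a) There are $c_0,\varepsilon_0>0$ such that, for large $n$, with $\mathbf P$-probability at least $c_0$, a raise at time $s$ is allowed and has $\Delta>\varepsilon_0$.*

*(b) Fix $K$ and $\eta\in(0,\frac12)$. Let $\mathcal M$ be the set of $\zeta$ such that*
$$q_j(\zeta')\ge(1-\eta)q_j(\zeta)\quad\text{and}\quad\Delta_j\ge\Delta/2$$
*for all $\zeta'\ge_J\zeta$ and all $j\in(b+3m,b+Km]$. Then $\mathbf P(\mathcal M)\to1$.*

*Proof.* (a) By (3.1), $\mathbf E\omega_{\gamma_s}^2$ is bounded. We claim that $\mathbf P(\omega_{\gamma_s}\le w)$ is bounded below for some $w<\operatorname{ess\,sup}\omega_0$.

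For $\beta=\infty$, this holds because $\mathbf E\omega_{\gamma_s}$ converges to the original value of $g(\xi)$. For $\beta=1$, take a bounded interval of positive probability whose right end $w$ is below the essential supremum. With probability bounded below, $|\omega_{\gamma_s}|\le C$ and $\tilde\omega_{\gamma_s}$ lies in this interval. Exchanging the two changes $Q(\gamma)$ by a bounded factor, and the claim follows.

Now use Lemma 5.1, or $q_s=1$ if $\beta=\infty$, and the independence of $\tilde\omega$. For small $c$, the event $\{\omega_{\gamma_s}\le w,\ q_s\ge c,\ \tilde\omega_{\gamma_s}\ge w+c\}$ has probability bounded below. On it, $\Delta\ge c^2$ by (6.1).

(b) For $\beta=\infty$, the selected path remains selected after any raises, so $\mathcal M$ has full measure. Let $\beta=1$, and let $\delta_i\ge0$ be the increase of the weight at time $i$. Expand $\prod_i(1+(e^{\delta_i}-1)\mathbf 1\{X_i=\gamma_i\})$, and group the terms by their last index. This gives $c_i\ge0$, independent of $j\ge b$, such that
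$$e^\Delta=1+\sum_{i\in J}c_iq_i,\qquad e^{\Delta_j}=1+\sum_{i\in J}c_iQ(X_i=\gamma_i\mid X_j=\gamma_j).$$
Apply Lemma 5.2 at $s+2m$. W.h.p. it gives $e^{\Delta_j}-1\ge(1-\eta)(e^\Delta-1)$ for all raises and all the stated $j$. Both inequalities follow, since $q_j(\zeta')=e^{\Delta_j-\Delta}q_j(\zeta)$. ∎

### 6.2. The conditional law of the future

Let $\mathcal G_j$ be generated by $\gamma_0,\dots,\gamma_j$ and by both weight fields on levels at most $j$. Let $\pi_j$ be the average of $q_j$ over the weights above level $j$, with $\gamma_j$ held fixed. Given $\mathcal G_j$, the rest of the configuration has law
$$\frac{q_j}{\pi_j}\,\mathbb P(d\omega_{>j})\,\mathbb P(d\tilde\omega_{>j})\,Q_{\gamma_j,v}(d\gamma_{>j}).\tag{6.2}$$
We always use the versions of conditional expectations given by (6.2).

Summing over the sites of level $j$ shows that $\nu(1/\pi_j)\le CN^d$. Hence, w.h.p.,
$$-Cn\le\log\pi_j\le0\quad\text{for all }j.\tag{6.3}$$

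Suppose that $|F|\le1$ and that $F$ depends on $s$ only through $I_{k+i}$. Given that interval, $a$ is uniform over $2^i$ multiples of $m$. Orthogonality of martingale increments and Doob's inequality therefore give
$$\mathbf E\max_{a\le j\le a+Km}\big|\nu(F\mid\mathcal G_j)-\nu(F\mid\mathcal G_a)\big|^2\le4K2^{-i}.\tag{6.4}$$

The next lemma says that an upward shift of $\log\pi_j$ after $J$ can be detected.

**Lemma 6.2.** *For $\alpha,\varepsilon\in(0,1)$ there are $K$ and events $\mathcal D=\mathcal D_J\subset\{\min_j\pi_j>0\}$ with $\limsup_n\mathbf P(\mathcal D^c)\le\varepsilon$ and the following property. No $\zeta\le_J\zeta'$, both in $\mathcal D$, satisfy*
$$\log\pi_j(\zeta')\ge\log\pi_j(\zeta)+\alpha\quad\text{for all }j\in(b+4m,b+Km].\tag{6.5}$$

*Proof.* For an interval $I$, put
$$M(I)=\max_{j\in I}\log\pi_j,\qquad D(I)=M(I+2|I|)-M(I-|I|).$$
We first show that $D(I_k)$ is tight. On the event (6.3), telescoping bounds the average over $k$ of the nonnegative quantity $M(I_{k+i})-M(I_k)$ by $Ci$. The two translates in $D(I_k)$ lie in $I_{k+i}$ except with probability $3\cdot2^{-i}$. When they do, their maxima obey the same average bound. Thus
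$$\mathbf P(|D(I_k)|>H)\le3\cdot2^{-i}+Ci/H+o(1).$$
Fix $H\ge1$ for which this probability is eventually at most $\varepsilon/4$.

Let $D_i$ be $D(I_{k+i})$ truncated to $[-H-1,H+1]$, and put $\Psi=\kappa^{-1}\sum_{i=2}^{\kappa+1}D_i$. The variable $D_i$ is $\mathcal G_{a+3\cdot2^im}$-measurable. By (6.4), the variables $D_i-\nu(D_i\mid\mathcal G_a)$ have covariances at most $CH^22^{-|i-i'|/2}$. Hence
$$\mathbf E\big|\Psi-\nu(\Psi\mid\mathcal G_a)\big|^2\le CH^2/\kappa.$$

Let $\mathcal D$ be the event that all $\pi_j>0$, that $|D(I_{k+i})|\le H$ for at least half of the indices $i$, and that $|\Psi-\nu(\Psi\mid\mathcal G_a)|<\alpha/4$. For large $\kappa$ it has the required probability. Take $K=3\cdot2^{\kappa+1}$.

Raises in $J$ do not change $\mathcal G_a$-measurable quantities. So (6.5) increases each $D(I_{k+i})$ by at least $\alpha$, and increases $\Psi$ by at least $\alpha/2$. This is impossible within $\mathcal D$. ∎

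### 6.3. Widths of typical sets

Fix $\delta=c_0/21$. Let $I$ be a dyadic interval with left end $a'$. Consider pairs $(\mathcal S,G)$ such that $G$ is $\mathcal G_{a'}$-measurable with values in $\{2^i\varepsilon_0:0\le i\le\infty\}$, and
$$\Delta\le G\quad\text{whenever }\zeta\le_I\zeta'\text{ and }\zeta,\zeta'\in\mathcal S.\tag{6.6}$$
The *width* $G(I)$ is the almost surely smallest $G$ for which there is such an $\mathcal S$ with $\nu(\mathcal S\mid\mathcal G_{a'})\ge1-\delta$. It exists because these pairs can be pasted along countable $\mathcal G_{a'}$-measurable partitions.

Any pair satisfying (6.6) bounds the widths of all dyadic subintervals of $I$ on the event $\{\max_j\nu(\mathcal S^c\mid\mathcal G_j)\le\delta\}$. Doob's inequality thus gives
$$\nu\big(G(I')\le G\text{ for all dyadic }I'\subset I\big)\ge1-\nu(\mathcal S^c)/\delta.\tag{6.7}$$

**Lemma 6.3.** *There is an integer $i_0$ such that, for large $n$, with $\mathbf P$-probability at least $1-4\delta$,*
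$$G(I_{k'})\le\max\{\varepsilon_0,\ G(I_{k+i_0})/2\}\quad\text{for all }k'\le k.\tag{6.8}$$

*Proof.* Choose $c\in(0,1]$ so that $\mathcal L=\{\max_{i\in J+4m}q_i\ge c\}$ eventually has $\mathbf P(\mathcal L^c)\le\delta^2/32$. This is possible by Lemma 5.1, and is trivial for $\beta=\infty$. Put $\eta=c/1000$. Take $K$ and $\mathcal D$ from Lemma 6.2 with $\alpha=c/100$ and $\varepsilon=\delta^2/4$. Take $\mathcal M$ from Lemma 6.1.

Let $I=I_{k+i_0}$, and let $(\mathcal S,G)$ realize $G(I)$. Define
$$f(\zeta)=1\wedge\frac1{2G}\max\{\Delta(\zeta_0,\zeta):\zeta_0\in\mathcal S,\ \zeta_0\le_I\zeta\},$$
with $f=0$ if the set is empty or $G=\infty$. This function is increasing for $\le_I$, and it is at most $1/2$ on $\mathcal S$. Therefore
$$f(\zeta')\ge f(\zeta)+\tfrac12\min\{1,\Delta/G\}\quad\text{if }\zeta\in\mathcal S\text{ and }\zeta\le_I\zeta'.\tag{6.9}$$

Write $f_j=\nu(f\mid\mathcal G_j)$. Let $\mathcal S'$ be the part of $\mathcal M\cap\mathcal D$ on which, for all $j\in[a,b+Km]$,
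$$|f_j-f_a|\le\eta,\qquad|\nu(\mathcal S\mid\mathcal G_j)-\nu(\mathcal S\mid\mathcal G_a)|\le\eta,$$
$$\nu(\mathcal M^c\mid\mathcal G_j)\le\eta,\qquad\nu(\mathcal L^c\mid\mathcal G_j)\le1/8.$$
By (6.4) and Doob's inequality, $\mathbf P(\mathcal S')\ge1-\delta^2$ if first $i_0$ and then $n$ are large. Also, the event $E=\{\nu(\mathcal S\mid\mathcal G_a)\ge1/2\}$ has probability at least $1-2\delta-o(1)$.

We claim that $\Delta\le G/2$ for all $\zeta\le_J\zeta'$ in $\mathcal S'\cap E$. Suppose not. Since $\zeta\in\mathcal M$, we then have $\Delta_i>G/4$ for all $i\in J+4m$.

Fix $j\in(b+4m,b+Km]$. Keep both configurations up to time $j$, and give them a common new future. This does not change the numbers $\Delta_i$. If the new version of $\zeta$ lies in $\mathcal S\cap\mathcal L$, then (6.1) and (6.9) show that $f$ increases by at least $c/8$. This event has conditional probability at least $1/2-\eta-1/8\ge1/4$.

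Integrate $1+f$ against (6.2), keeping only the futures for which the new version of $\zeta$ lies in $\mathcal M$. We obtain
$$\pi_j(\zeta')\big(1+f_j(\zeta')\big)\ge(1-\eta)\,\pi_j(\zeta)\Big(1+f_j(\zeta)+\frac c{32}-3\eta\Big).$$
Since $f_a(\zeta')=f_a(\zeta)$, we have $f_j(\zeta')\le f_j(\zeta)+2\eta$. Hence
$$\frac{\pi_j(\zeta')}{\pi_j(\zeta)}\ge(1-\eta)\Big(1+\frac c{64}-\frac{5\eta}2\Big)\ge e^{c/100}.$$
This holds for every $j$ in the range (6.5), contrary to Lemma 6.2. The claim follows.

Now apply (6.7) to $J$ and $\mathcal S'$, with the bound $\max\{\varepsilon_0,G/2\}$ on $E$ and $\infty$ off $E$. ∎

*Proof of Proposition 2.6.* Let $\chi=1/(4i_0)$. Suppose that, for arbitrarily large $n$, some event $\{|L(0,v)-w|\le N^\chi\}$ has probability greater than $1-\delta^2$. By (6.7), all widths are at most $4N^\chi$ with probability at least $1-\delta$.

By Lemma 6.3 and Markov's inequality, (6.8) holds for at least half of the values of $k$ with probability at least $1-8\delta$. Among these we can select $n/(2i_0)$ values spaced at least $i_0$ apart. Each one halves the width until it reaches $\varepsilon_0$. Since $4N^\chi2^{-n/(2i_0)}\to0$, we get $G(\{s\})=\varepsilon_0$ with probability at least $1-9\delta$.

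So there are events $\mathcal S_s$ with $\mathbf P(\mathcal S_s)\ge1-10\delta$ such that no raise at $s$ with $\Delta>\varepsilon_0$ has both ends in $\mathcal S_s$. The exchange preserves $\mathbb P\otimes\mathbb P$ and does not decrease $Q(\gamma)$. Hence the configurations that it sends outside $\mathcal S_s$ have probability at most $10\delta$. Lemma 6.1(a) now gives $c_0\le20\delta$, a contradiction. ∎

## 7. Strict concavity in the directed case

**Lemma 7.1.** *If $\beta=1$ and $\xi$ is not extreme in $\mathcal F$, then condition (b) of Proposition 2.6 holds.*

*Proof.* Suppose that $\rho\in\mathcal F$ lies in a proper face of $\mathcal U$. Take a step $z$ outside that face. Insert $k=\lfloor\varepsilon n\rfloor$ copies of $z$, at a prescribed set of times, into every path from $0$ to $\hat x_n(\rho)$. The original steps still see an i.i.d. environment, and different sets of times give disjoint families of paths. Apply Jensen's inequality, first to the inserted weights and then to the choice of times. This gives
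$$\mathbb EL(0,\hat x_n(\rho)+kz)\ge o(n)-Ck+\log\binom{n+k}k.$$
For small $\varepsilon$ and large $n$ this is positive, which is impossible. So $\mathcal F\subset\operatorname{ri}\mathcal U$.

Next suppose that $g_a(\rho)=0$ for some $\rho\in\mathcal F$. The law of maximal entropy with mean $\rho$ has the form $e^{-\varphi(z)}$ with $\varphi$ linear. Put
$$S=\varphi+t\log\mathbb Ee^{\omega_0}-h.$$
Then $S(\rho)=0$, while $S>g_a\ge0$ on the nonempty set $\mathcal F\setminus\{\rho\}$. So $S$ has mean zero and positive variance under this step law.

For $x$ on level $n$, let $W_n(x)=e^{L(0,x)-S(x)}$. Then $W_n(x)\,\mathbb P(d\omega)$ defines a probability $\tilde{\mathbb P}$ on pairs $(\omega,x)$. Under it, $x$ is the position after $n$ steps of the walk with this step law.

As in Comets and Vargas [7], we have $\sum_x\mathbb EW_n(x)^\theta\ge1$ for every $\theta\in(0,1)$. Otherwise submultiplicativity would make $W_{jn}(\hat x_{jn}(\rho))$ decay exponentially in $j$, whereas $g(\rho)=S(\rho)=0$.

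Let $U=\log W_n(x)$. We have $\tilde{\mathbb E}e^{-U}\le Cn^d$, and letting $\theta\uparrow1$ gives $\tilde{\mathbb E}U\le0$. Hence $\tilde{\mathbb E}|U|\le C\log n$. By the central limit theorem, for large $C'$ and $n$,
$$\tilde{\mathbb P}\big(S(x)\ge n^{1/3},\ |U|\le C'\log n\big)\ge1/4.$$
Writing $P_n=\max_{t(x)=n}L(0,x)$, we deduce that $\mathbb P(P_n\ge n^{1/4})\ge n^{-C_3}$ for some integer $C_3$.

Put $M=n^{C_3+2}$. The translates of $P_n$ by $\hat x_{jn}$, for $0\le j<M/n$, are independent. So w.h.p. one of them is at least $n^{1/4}$. Let $R$ be the maximum of $L(x,x+\hat x_k)^-$ over $x\succeq0$ and $k$ with $t(x),k\le M$. Proposition 2.5, with $p$ large, gives $\mathbb ER=M^{o(1)}$. Using the best translate and traveling in direction $\xi$ before and after it, we find
$$\mathbb EP_M\ge\tfrac12n^{1/4}-3\,\mathbb ER>0.$$
But $\mathbb EP_n$ is superadditive, so (3.3) implies $\mathbb EP_M\le0$. ∎

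*Proof of Theorems 2.1 and 2.3.* Suppose that $g$ is affine on a nondegenerate segment with midpoint $\xi$. Restrict the steps to the smallest face of $\mathcal U$ containing $\xi$, and restrict the lattice to the group they generate. We may then assume that $\xi\in\operatorname{ri}\mathcal U$.

The segment lies in $\mathcal F$, so $\xi$ is not extreme. Since $\mathbb EL(0,\hat x_N)\le0$, Proposition 2.5 gives
$$\mathbb E|L(0,\hat x_N)|\le2\,\mathbb EL(0,\hat x_N)^-=O(N^c)\quad\text{for every }c>0.\tag{7.1}$$
This is incompatible with the conclusion of Proposition 2.6.

For $\beta<\infty$, Lemma 7.1 shows that Proposition 2.6 applies, so no such segment exists. For $\beta=\infty$, the original $g$ must equal $\operatorname{ess\,sup}\omega_0$ at $\xi$. Being affine and bounded by that value, it equals it on the whole segment. If the essential supremum is finite and is not an atom, apply (3.1) to the indicators of weights close to it. This shows that $g$ stays strictly below it. ∎

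*Proof of Corollary 2.2.* By Theorem 2.1, the maximizer in (1.1) is unique. So the convex function (1.1) has a unique subgradient at every point, and is continuously differentiable. Its gradient is the unique zero of the strictly convex function (1.2). The large deviation upper bound gives the exponential decay. ∎

## 8. Strict convexity in first-passage percolation

*Proof of Theorem 2.4.* Suppose that $\xi$ is the midpoint of a nondegenerate segment in $\{\mu=1\}$. Choose a linear form $t\le\mu$ with $t(\xi)=1$, and put
$$L(x,y)=t(y-x)-T(x,y),\qquad g=t-\mu,\qquad\mathcal F=\{t=\mu=1\}.$$
Let $\hat x_n(\rho)=\lfloor n\rho\rfloor$. Every pair of points is now admissible, and $Q_{x,y}(\gamma)$ is the indicator that $\gamma$ is the unique geodesic. Superadditivity, the bound $\mathbb EL\le g\le0$, and (3.4) are immediate. The shape theorem gives (3.3).

We use two standard facts.

- By [15, Proposition 5.8], the probability that some self-avoiding path from $0$ with $n$ edges has weight less than $n/C$ is exponentially small. Together with the moment assumption, this shows that a geodesic between points at distance at most $n$ has at most $Cn$ edges, except with probability $O(n^{-p})$ for every $p$.
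- The probability that several events occur on disjoint sets of edges is at most the product of their probabilities. This is the BK inequality [6]; see [2] for general product spaces.

*The upper bound.* Directedness was used at four places in Lemma 3.1 and Section 4. They are modified as follows.

1. The paths $\gamma^\rho$ have at most $Cn$ steps w.h.p., and we include this in $\Omega_{m,n}$. This bounds the numbers of blocks and pieces. It also gives $N_{m,n}(\theta)\le Cm|\theta|$ and supplies the constant $C_0$.

2. In Lemma 3.1, many blocks may start in one cube. Call a path of at most $l$ edges *fast* if its weight is less than $\mu(\text{increment})-\varepsilon l$. Apply the shape theorem at the points of a fine finite net of the cube. It shows that the probability $q$ that a fast path starts in the cube tends to zero as $l\to\infty$. By the BK inequality, $j$ disjoint fast paths start there with probability at most $q^j$. Each block has $L_k-g(u_k)\le Cl$. So (3.1), applied to the maximal numbers of disjoint fast paths, gives $\sum(L_k-g(u_k))^+\le(C\varepsilon+o_l(1))n$, as required.

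3. Finite range of dependence was used in Lemma 4.1 and for the variables $Y_j$ in Section 4.3. There we allow only paths with at most $Cm$ edges, respectively $C\varepsilon m$ edges. This can only decrease $L$. By the bound on geodesic lengths, it changes the variables concerned by $o(1)$ in $L^p$.

4. In Lemma 4.2(a), the $M$ crossings are witnessed by edge-disjoint segments of a geodesic. The bound $q_m^M$ follows from the BK inequality.

The rest is unchanged. As in (7.1), we get $\mathbb E|L(0,v)|=O(|v|^c)$ for every $c>0$, when $v$ stays within bounded distance of $\mathbb R_+\xi$.

*The lower bound.* By symmetry, assume $\xi_1>0$. Choose such a $v$ with $v_1=N=2^n$. For $1\le j\le N$, let $e(j)$ be the edge by which $\gamma$ first reaches $\{x_1=j\}$. Let $\tilde\tau$ be an independent copy of the weights. A raise at time $j$ now exchanges $\tau_{e(j)}$ and $\tilde\tau_{e(j)}$ when the latter is smaller.

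Let $\mathcal G_j$ be generated by both weight fields in the half-space $\{x_1\le j\}$ and by the path up to and including $e(j)$. A raise at time $j$ does not affect $\mathcal G_{j-1}$. Formula (6.2) holds with $q_j=Q(\gamma)$, with counting measure on the continuations of the path, and with $\pi_j$ the normalizing constant.

A unique geodesic remains the unique geodesic after raises. Taking $\Delta_j$ to be the decrease in the weight of the path up to $e(j)$, we get (6.1) and Lemma 6.1(b). The event $\mathcal L$ has full measure.

Given the weights in the half-space, the initial part of the geodesic is determined by its endpoint. W.h.p. that endpoint is one of $O(N^d)$ sites. A union bound over these sites and over $j$ gives (6.3).

For Lemma 6.1(a), let $w=\operatorname{ess\,inf}\tau_e$. Since $w$ is not an atom, (3.1) and the bound on geodesic lengths give an $\varepsilon_0>0$ such that w.h.p. at least half of the edges $e(j)$ have weight above $w+2\varepsilon_0$. Independently, $\tilde\tau_{e(s)}<w+\varepsilon_0$ with positive probability.

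These are all the inputs to Lemmas 6.2 and 6.3 and to the proof of Proposition 2.6. Hence $\mathbb P(|L(0,v)|>N^\chi)\ge\delta^2$ for large $n$. This contradicts the upper bound. ∎
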